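# A capacity test for pathwise uniqueness of one-dimensional SDEs

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study pathwise uniqueness for $dX=\sigma(X)\,dW$ when $\sigma$ is measurable and bounded between two positive constants. We determine exactly which moduli of continuity guarantee uniqueness: the Yamada–Watanabe integral condition is sharp in this non-degenerate class, and it is enough to impose it in $L^2$. We also show that a closed set is removable for pathwise uniqueness if and only if it has zero logarithmic capacity. Behind these results is a capacity test, which is always sufficient and is necessary for non-resonant coefficients. The main tool is the EMCEL scale factor of Ankirchner, Kruse, Löhr and Urusov, with the speed measure replaced by the local variance of $\sigma$.

## 1. The problem and the results

Call a Borel function $\sigma:\mathbb R\to[\lambda,\Lambda]$, with $0<\lambda\le\Lambda<\infty$, *elliptic*. The equation
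$$dX_t=\sigma(X_t)\,dW_t$$
then has a weak solution, unique in law. We write **PU** for pathwise uniqueness from every starting point. Solutions hit every point, so if PU fails, it fails from every starting point. There is then no strong solution, by [4].

### Previously known results

PU is known under each of the following conditions.

- $|\sigma(x)-\sigma(y)|\le\rho(|x-y|)$ with $\int_{0+}\rho^{-2}=\infty$ (Yamada–Watanabe [15]).
- $\sigma$ has locally bounded variation (Nakao [11]), or locally finite quadratic variation (Le Gall [8]).
- $|\sigma(x)-\sigma(y)|\le(f(x)+f(y))\rho(|x-y|)$ with $f\in L^2_{\rm loc}$ and $\int_{0+}\rho^{-2}=\infty$. This covers $\sigma\in H^{1/2}_{\rm loc}$. See Engelbert–Schmidt [5], Champagnat–Jabin [3] and Menoukeu-Pamen–Ouknine–Tangpi [10].

Ouknine, Russo and Trutnau [12] treat skew Brownian motions whose interfaces accumulate at one point.

In the other direction, Barlow [2] constructed, for every $\alpha<1/2$, an elliptic $\alpha$-Hölder coefficient without PU. The usual examples showing that the integral condition itself is optimal need $\sigma$ to vanish. The recent sharp counterexamples of Hess-Childs and Rowan [6] concern time-dependent drifts in dimension two.

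To my knowledge, the exact threshold for elliptic $\sigma$ has remained open, as has the description of the removable sets.

### New results

Put
$$\omega_{p,R}(h)=\sup_{0<z\le h}\|\sigma(\cdot+z)-\sigma\|_{L^p(-R,R-z)}.$$

**Theorem A (the exact modulus).** Let $1\le p\le\infty$ and let $\rho:(0,1]\to(0,\infty)$ be nondecreasing. If $p<2$, assume that $\rho^p$ is concave. The following are equivalent:

1. PU holds for every elliptic $\sigma$ such that $\omega_{p,R}(h)=O(\rho(h))$ for each $R$.
2. $\displaystyle\int_0^1\rho(h)^{-\min(p,2)}\,dh=\infty$.

The counterexamples are Weierstrass series for $p\ge2$, and take only the values 1 and 2 for $p<2$.

The case $p=\infty$ closes the gap between [15] and [2]. The case $p=1$ is the optimal form of Nakao's theorem. For elliptic $\sigma$ and monotone $\rho$, the case $p=2$ contains all three criteria listed above. It also covers the whole Besov class $B^{1/2}_{2,\infty}$.

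A closed set has *zero logarithmic capacity* if it carries no probability measure $\mu$ with $\iint\log^+\frac1{|x-y|}\,d\mu\,d\mu<\infty$.

**Theorem B (removable sets).** Let $K\subset\mathbb R$ be closed.

(a) Suppose $K$ has zero logarithmic capacity and $\sigma$ is elliptic. If, near each point outside $K$, $\sigma$ agrees with some elliptic coefficient satisfying PU, then $\sigma$ satisfies PU.

(b) If $K$ has positive logarithmic capacity, there is an elliptic $\sigma$ that is $C^\infty$ outside $K$ and does not satisfy PU.

**Theorem C (Weierstrass coefficients).** Let $\sigma(x)=c+\sum_{k\ge0}c_k\cos(2^kx)$, where $c_k>0$, $c>\sum c_k$, and $2^{\gamma-1}\le c_{k+1}/c_k\le2^{-\gamma}$ for some $\gamma>0$. Then PU holds if and only if $\sum_k2^{-k}c_k^{-2}=\infty$.

### The general test

Throughout, $r$ ranges over $\{2^{-k}:k\ge0\}$. Define the local variance and an associated energy by
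$$V_r(x)=\iint\big(\sigma(x+ru)-\sigma(x+rv)\big)^2e^{-|u|-|v|}\,du\,dv,\qquad m_r(dx)=(V_r(x)+r^2)\,dx,$$
$$\mathcal E_r(w)=r\int w'^2\,dx+\frac1r\int w^2\,dm_r .$$
For compact $K$, set
$$\operatorname{Cap}_\sigma(K)=\inf\Big\{\sum_r\mathcal E_r(w_r):\ w_r\in H^1(\mathbb R),\text{ finitely many nonzero},\ \sum_rw_r\ge1\text{ on }K\Big\}.$$

The EMCEL scheme [1] chooses a step size at each point by prescribing the integral of a tent function against the speed measure. We do the same with $m_r$. With $H=4\Lambda^2+1$, define $a_r(x)$ by
$$\int\theta_{r,x}\,dm_r=Hr^2,\qquad\theta_{r,x}(u)=\big(a_r(x)-|u-x|\big)^+.\tag{1}$$
As we shall see, two solutions at distance $r$ can travel a distance of order $a_r(x)$ before their separation changes appreciably.

Let $s$ be the inverse of a primitive of $1/\sigma$. It is bi-Lipschitz, and $s'=\sigma\circ s$ a.e. Put
$$\Delta_\ell v(t)=\frac{v(t+\ell)-v(t)}{s(t+\ell)-s(t)}-\frac{v(t)-v(t-\ell)}{s(t)-s(t-\ell)},\qquad b_\ell(t,D)=\Delta_\ell[s(\cdot+D)](t).$$
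Thus $b_\ell$ measures the bending of the curve $t\mapsto(s(t),s(t+D))$.

Call $\sigma$ **non-resonant** if for every $R$ there is $\kappa>0$ such that
$$\int\theta_{r,x}(u)\big[b_r(s^{-1}(u),D)^2+r^2\big]\,du\ge\kappa r^2\quad\text{for all }r,\ |x|\le R,\ r/2\le|D|\le2r.\tag{2}$$
This says that bending accounts for a fixed share of the oscillation in (1).

**Theorem D (capacity test).** Let $\sigma$ be elliptic.

(a) If $\operatorname{Cap}_\sigma(K)=0$ for all compact $K$, then PU holds.

(b) If $\sigma$ is non-resonant, the converse is true.

Section 6 shows that non-resonance cannot be dropped from (b), so the test does not characterize PU for every elliptic coefficient. Theorems A–C have no non-resonance hypothesis.

**Notation.** $B(x,h)=[x-h,x+h]$, and $M$ is the Hardy–Littlewood maximal operator. Constants in $\lesssim$ may depend on $\lambda,\Lambda$ and other fixed parameters, but not on $r$, $x$ or the test functions.

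## 2. The EMCEL radius

The definition of $V_r$ gives $V_r\le4\Lambda^2$ and, for each fixed $A$,
$$V_r(x)\le e^{2|x-y|/r}V_r(y),\qquad\inf_c\int_{B(x,Ar)}(\sigma-c)^2\lesssim rV_r(x).\tag{3}$$
Fix $r$ and write $a=a_r$, $\theta_x=\theta_{r,x}$. Part (i) below is the comparison principle of [1]. Part (iii) is a one-dimensional inequality of the type due to Otelbaev, Fefferman–Phong and Shen.

**Lemma 1.**

(i) The function $a$ is 1-Lipschitz, $r\le a\le\sqrt H$, and $m_r(B(x,a(x)/2))\le2Hr^2/a(x)$.

(ii) $\int\theta_x(u)\,a(x)^{-2}\,dx\le8$ for every $u$.

(iii) $\mathcal E_r(w)\asymp r\int(w'^2+w^2/a^2)\,dx$.

(iv) If $\varphi\ge0$ and $\int_{B(z,r)}\varphi\lesssim rV_r(z)$ for all $z$, then
$$\int\theta_x\varphi\lesssim r^2,\qquad\int_{B(x,a(x)/2+2r)}\varphi\lesssim r^2/a(x).$$

*Proof.* (i) If $a(y)>a(x)+|x-y|$, then $\theta_y>\theta_x$ on the support of $\theta_x$, contradicting (1). The bounds on $a$ hold because the density of $m_r$ lies in $[r^2,H]$. The last claim holds because $\theta_x\ge a(x)/2$ on $B(x,a(x)/2)$.

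(ii) Where $\theta_x(u)>0$, part (i) gives $\theta_x(u)\le a(u)$ and $a(x)\ge\max(|u-x|,a(u)/2)$. Integrate these bounds in $x$.

(iii) Averaging against the probability measure $\theta_x\,dm_r/(Hr^2)$ gives
$$\frac{w(x)^2}{a(x)^2}\lesssim(Mw')(x)^2+\frac1{r^2a(x)^2}\int w^2\theta_x\,dm_r.$$
Integrating, and using (ii) and the maximal theorem, proves "$\gtrsim$".

Conversely, by (i),
$$w(u)^2\lesssim\int_{B(u,a(u)/4)}\big(w^2/a+aw'^2\big)(v)\,dv,$$
and $u\in B(v,a(v)/2)$ for all $v$ in this interval. Integrate against $m_r(du)$ and use the last bound in (i).

(iv) Since $a\ge r$, we have $\theta_x(u)\lesssim r^{-1}\int_{B(u,r)}\theta_x$. Fubini's theorem gives $\int\theta_x\varphi\lesssim\int\theta_xV_r\le Hr^2$.

For the second bound, (3) gives $\int_{B(z,3r)}\varphi\lesssim rV_r(z)$. Integrate over $z\in B(x,a(x)/2)$ and use (i). ∎

## 3. Zero capacity implies uniqueness

Let $X,Y$ be solutions with the same $W$ and the same starting point. Put $Z=Y-X$ and $\delta=\sigma(Y)-\sigma(X)$, and let $L$ be the local time of $Z$ at 0. Fix $T>0$ and define
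$$\nu(A)=\mathbb E\int_0^T1_A(X_t)\,dL_t .$$
This measure records where the solutions separate. By Tanaka's formula, $\nu(\mathbb R)=\mathbb E|Z_T|$.

**Proposition 2.** There are $c\in(0,1/8]$ and $C<\infty$, depending only on $\lambda,\Lambda,T$, such that
$$\sum_r\frac{a_r(x)}r\,\nu\big(B(x,c\,a_r(x))\big)\le C\qquad\text{for all }x.\tag{4}$$

*Proof.* As in Le Gall's argument [8], consider $X^\xi=X+\xi Z$ for $\xi\in[0,1]$. This is a martingale with volatility $\sigma^\xi=\sigma(X)+\xi\delta\in[\lambda,\Lambda]$. Its expected local time at any level, up to time $T$, is at most $\Lambda\sqrt T$.

Fix $x$ and put $\alpha=\alpha_r=\varepsilon a_r(x)$, where $\varepsilon\le1/8$ is chosen below.

**Step 1.** We show that, uniformly in $\xi$,
$$\sum_r\mathbb E\int_0^T1_{\{|X^\xi-x|\le\alpha_r,\ r/2\le|Z|\le r\}}\Big(\frac{\alpha_r\delta^2}{r^2}+\frac1{\alpha_r}\Big)dt\lesssim1.\tag{5}$$

For each $r$, define successive cycles $[S,\tau]$. A cycle starts at the first time $S$, not before the end of the previous cycle, at which the event in (5) holds. It ends when $|X^\xi-x|=4\alpha$ or $|Z-Z_S|=r/4$. By continuity the cycles do not accumulate. During a cycle,
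$$r/4\le|Z|\le5r/4,\qquad X,Y\in B(x,a_r(x)/2+2r).$$

Write $\mathbb E_S$ for conditional expectation at time $S$. Optional stopping gives $\mathbb E_S(\tau-S)\lesssim\alpha^2$. Hence $X$ and $Y$ each gain expected local time $O(\alpha)$ at any level during a cycle.

Let $g(u)=r^{-1}\int_{B(u,2r)}(\sigma(u)-\sigma(v))^2dv$. Averaging over $B(X,2r)\cap B(Y,2r)$ shows that $\delta^2\le g(X)+g(Y)$ whenever $|Z|\le2r$. By (3), Lemma 1(iv) applies to $g$. The occupation formula yields
$$\mathbb E_S(Z_\tau-Z_S)^2=\mathbb E_S\int_S^\tau\delta^2dt\le C_1\frac{\alpha r^2}{a_r(x)}=C_1\varepsilon r^2,$$
with $C_1$ independent of $\varepsilon$.

Fix $\varepsilon$ so that $16C_1\varepsilon\le1/2$. Then $|X_\tau^\xi-x|=4\alpha$ with conditional probability at least $1/2$. By Tanaka's formula, $X^\xi$ gains expected local time at least $\alpha$ at $x$ in each cycle.

Let $N_r$ count the cycles started by time $T$. They all end before the first time $T'\ge T$ at which $|X^\xi-x|\ge\sqrt H$. The expected local time at $x$ up to $T'$ is at most $\Lambda\sqrt T+\sqrt H$. Any given time lies in cycles of at most three scales $r$. Therefore
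$$\sum_r\alpha_r\,\mathbb EN_r\le3(\Lambda\sqrt T+\sqrt H).$$
Each cycle contributes $O(\alpha_r)$ to (5) in conditional expectation, which proves (5).

**Step 2.** Put
$$\psi(u)=\psi_r(u)=\Big(\alpha-\Lambda^2\Big|\int_x^u\sigma^{-2}\Big|\Big)^+,\qquad U=\int_X^Y\psi(u)\,du=Z\int_0^1\psi(X^\xi)\,d\xi .$$
The function $\psi$ is supported in $B(x,\alpha)$, and $|\psi'|\lesssim1$. Also $\psi\ge\alpha/2$ on $B(x,ca_r(x))$, where $c=\varepsilon\lambda^2/(2\Lambda^2)$. By the Itô–Tanaka formula,
$$dU=\Gamma\,dW+\tfrac12\big[(\sigma^2\psi')(Y)-(\sigma^2\psi')(X)\big]dt,$$
$$\Gamma=(\psi\sigma)(Y)-(\psi\sigma)(X)=\int_0^1\big[\psi'(X^\xi)Z\sigma^\xi+\psi(X^\xi)\delta\big]d\xi.$$

Let $\chi$ be smooth and even, with $1_{[-1/2,1/2]}\le\chi\le1_{[-1,1]}$. Put $j(z)=r^{-1}\operatorname{sgn}(z)\chi(z/r)$. Let $j',j''$ be its derivatives away from 0; they vanish unless $r/2\le|z|\le r$. Then
$$\begin{aligned}\mathbb E[j(Z_T)U_T]=\frac1r\int\psi\,d\nu&+\frac12\,\mathbb E\int_0^Tj(Z)\big[(\sigma^2\psi')(Y)-(\sigma^2\psi')(X)\big]dt\\&+\mathbb E\int_0^T\big[j'(Z)\Gamma\delta+\tfrac12j''(Z)U\delta^2\big]dt.\end{aligned}\tag{6}$$

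To justify (6), replace $\operatorname{sgn}z$ by $\iota_n(z)=\iota(nz)$, where $\iota$ is smooth, odd and equal to 1 on $[1,\infty)$. For fixed $r$ we have $U=\psi(X)Z+O(Z^2)$ and $\Gamma=\psi(X)\delta+O(|Z|)$. The additional Itô terms are therefore
$$\tfrac1{2r}\,\psi(X)\,(z\iota_n)''(Z)\,d\langle Z\rangle+O(1_{\{0<|Z|<1/n\}})\,dt.$$
By the occupation formula, their expected integral tends to $r^{-1}\int\psi\,d\nu$.

We now sum (6) over $r$ and bound the three other terms.

*The left side.* Its sum is at most $\sqrt H\,\mathbb E\sum_{r\ge|Z_T|}|Z_T|/r\le2\sqrt H$.

*The last term.* Its integrand is bounded in absolute value by a constant times
$$1_{\{r/2\le|Z|\le r\}}\Big(\frac{|\delta|}r+\frac{\alpha\delta^2}{r^2}\Big)\int_0^11_{\{|X^\xi-x|\le\alpha\}}\,d\xi.$$
Since $|\delta|/r\le\alpha\delta^2/r^2+1/\alpha$, the sum is bounded by (5).

*The middle term.* From left to right, $\sigma^2\psi'$ takes the values $0,\Lambda^2,-\Lambda^2,0$. Its only downward jump is at $x$. Also $\sum_r|j(Z)|\le2/|Z|$. So the sum is at least
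$$-2\Lambda^2\,\mathbb E\int_0^T\frac{1_{\{X\wedge Y<x<X\vee Y\}}}{|Z|}\,dt.$$
This integrand is at most $\liminf_{h\to0}(2h)^{-1}\int_0^11_{\{|X^\xi-x|<h\}}d\xi$. By Fatou's lemma, the expectation is at most $\lambda^{-2}\Lambda\sqrt T$.

Thus $\sum_rr^{-1}\int\psi_r\,d\nu\lesssim1$, which gives (4). ∎

**Proof of Theorem D(a).** Let $K$ be compact, let $\eta=c/4$, and put
$$n_r(v)=\nu\{x\in K:|x-v|\le\eta a_r(x)\}.$$
If $B(x,\eta a_r(x))$ meets $B(y,\eta a_r(y))$, then $|x-y|\le ca_r(x)$ by Lemma 1(i). So Fubini's theorem and (4) give
$$\sum_r\frac1r\int n_r^2\,dv\lesssim\nu(K).$$
Moreover, $|w(x)|\lesssim\int_{B(x,\eta a_r(x))}(|w'|+|w|/a_r)$. For any admissible family $(w_r)$, Cauchy–Schwarz and Lemma 1(iii) give
$$\nu(K)\le\sum_r\int_K|w_r|\,d\nu\lesssim\sum_r\int\Big(|w_r'|+\frac{|w_r|}{a_r}\Big)n_r\,dv\lesssim\Big(\sum_r\mathcal E_r(w_r)\Big)^{1/2}\nu(K)^{1/2}.$$
Hence $\nu(K)\lesssim\operatorname{Cap}_\sigma(K)$. If all these capacities vanish, then $\mathbb E|Z_T|=0$ for every $T$. ∎

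**Proof of Theorem A, 2 ⇒ 1.** Fix $R$ and put $\omega=\omega_{2,R+2}$. Then $\omega^2\lesssim\rho^{\min(p,2)}$, by Hölder's inequality if $p\ge2$ and by boundedness of $\sigma$ if $p<2$. Hence $\sum_rr/\omega(r)^2=\infty$.

Let $\zeta$ be a smooth cutoff, equal to 1 on $[-R,R]$ and supported in $[-R-1,R+1]$. Subadditivity of $\omega$ gives $\int\zeta^2V_r\lesssim\omega(r)^2+e^{-1/r}$. Therefore $\mathcal E_r(\zeta)\lesssim r+\omega(r)^2/r$, and $\sum_r\mathcal E_r(\zeta)^{-1}=\infty$.

On a finite set of scales, take $w_r=\beta_r\zeta$, with $\beta_r$ proportional to $\mathcal E_r(\zeta)^{-1}$ and $\sum\beta_r=1$. The total energy is $(\sum\mathcal E_r(\zeta)^{-1})^{-1}$, which can be made arbitrarily small. Now apply Theorem D(a). ∎

**Proof of Theorem B(a).** Suppose $\sigma$ agrees on an open interval $I$ with a coefficient satisfying PU, and let $J\subset I$ be compact. From any stopping time at which $X=Y\in J$, the solutions coincide until they leave $I$, by the usual localization of pathwise uniqueness. So $L$ is constant on that time interval. Successive such intervals cover $\{t:X_t=Y_t\in J\}$, and hence $\nu(J)=0$.

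Thus $\nu$ is carried by $K$. Since $a_r\ge r$, (4) gives $\sup_x\sum_r\nu(B(x,cr))<\infty$. So $\nu$ has finite logarithmic energy, and must vanish. ∎

## 4. Uniqueness produces test functions

Let $\partial_\sigma=\sigma(x)\partial_x+\sigma(y)\partial_y$. We first show that PU allows the kink of $|y-x|$ to be smoothed at vanishing cost.

**Proposition 3.** If PU holds, then for every $R$ there are smooth functions $f_n$ such that, in $L^2([-R,R]^2)$,
$$\partial_yf_n\to\operatorname{sgn}(y-x),\qquad\partial_\sigma\nabla f_n\to0.$$

*Proof.* Take $P>2R$ and replace $\sigma$ by the $P$-periodic extension of its restriction to $[-P/2,P/2)$. PU persists by Theorem B(a). We work on the torus $(\mathbb R/2P\mathbb Z)^2$ and put $f_0(x,y)=\operatorname{dist}(y-x,2P\mathbb Z)$.

Let $\sigma_j$ be mollifications converging a.e. to $\sigma$. For $0<\eta<1/2$, let $f=f_{\eta,j}\in C^2\cap H^3$ solve the uniformly elliptic equation
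$$f-f_0=\sigma_j(x)^2f_{xx}+2(1-\eta)\sigma_j(x)\sigma_j(y)f_{xy}+\sigma_j(y)^2f_{yy}.\tag{7}$$
Then
$$f(x,y)=\mathbb E_{x,y}\int_0^\infty\tfrac12e^{-t/2}f_0(X_t,Y_t)\,dt,$$
where $X,Y$ have coefficient $\sigma_j$ and their Brownian motions have correlation $1-\eta$. We claim that
$$\|f_{\eta,j}-f_0\|_\infty\to0\qquad\text{as }(\eta,j)\to(0,\infty).\tag{8}$$

Take any such sequence of parameters, and convergent starting points. The joint laws of the solutions and their noises are tight. Every limit is a pair of solutions for $\sigma$ driven by one Brownian motion. This is the standard passage to the limit for measurable coefficients [7, §2.6]: one approximates $\sigma$ in $L^2$ by continuous functions and uses the uniform local-time bound $\mathbb E\int_0^t|\varphi(X_u)|\,du\le C_t\|\varphi\|_{L^1(0,P)}$ for periodic $\varphi$, and the same bound for $Y$.

By PU and periodicity, the limiting difference $Y-X$ is absorbed on $P\mathbb Z$. Between consecutive points of $P\mathbb Z$, $f_0$ is an affine function of $y-x$. So $f_0(X,Y)$ is a bounded martingale in the limit, and (8) follows.

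Next we use the classical fact that a derivative of a solution of a planar non-divergence equation solves a divergence-form equation. Put $q=f_y$, $q_0=\partial_yf_0$ and $\varrho=\sigma_j(y)/\sigma_j(x)$. Divide (7) by $\sigma_j(x)^2$ and differentiate in $y$:
$$\sigma_j(x)^{-2}(q-q_0)=q_{xx}+\partial_y\big(2(1-\eta)\varrho q_x+\varrho^2q_y\big).$$
Multiplying by $q$ and integrating gives
$$(1-\eta)\!\int(q_x+\varrho q_y)^2+\eta\!\int(q_x^2+\varrho^2q_y^2)+\int\frac{(q-q_0)^2}{\sigma_j(x)^2}=-\int\frac{q_0\,\partial_y(f-f_0)}{\sigma_j(x)^2}.$$
For fixed $x$, the function $q_0=\pm1$ changes sign twice. So the right side is $O(\|f-f_0\|_\infty)$. The symmetric estimate holds for $f_x$.

For fixed $\eta$, the $f_{\eta,j}$ are therefore bounded in $H^2$. Let $f_\eta$ be a weak subsequential limit. Since $\sigma_j\to\sigma$ boundedly a.e., lower semicontinuity and (8) give
$$\|\partial_\sigma\nabla f_\eta\|_2+\|\partial_yf_\eta-q_0\|_2\to0\qquad(\eta\to0).$$
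Approximate $f_\eta$ in $H^2$ by smooth functions, and note that $q_0=\operatorname{sgn}(y-x)$ on $[-R,R]^2$. ∎

### The test functions

Assume PU. We use the bi-Lipschitz coordinates $(x,y)=(s(t),s(t+D))$, in which $\partial_\sigma=\partial_t$. Fix a compact interval $I$ of values of $t$, large enough for the argument at hand. For smooth $f$, put
$$q(t,D)=f_y,\qquad G(t,D)=|\partial_\sigma\nabla f|\,1_I(t),\qquad\epsilon(f)^2=\int_{-2}^2\int_I\big[G^2+(q-\operatorname{sgn}D)^2\big]dt\,dD.$$
By Proposition 3, $\epsilon(f)$ can be made arbitrarily small. Define
$$u_r^\pm(t)=\frac1r\int_r^{2r}q(t,\pm D)\,dD,\qquad w_r^\pm=u_r^\pm-u_{r/2}^\pm,\qquad w_r=w_r^+-w_r^-.$$
By Cauchy–Schwarz,
$$r\,w_r'(t)^2\lesssim\int_{r/2\le|D|\le2r}G(t,D)^2\,dD,\qquad\sum_rr\int_I(w_r'^2+w_r^2)\,dt\lesssim\epsilon(f)^2.\tag{9}$$

Since $q$ is continuous across $D=0$, the series $\sum_rw_r$ converges uniformly on $I$ to $u_1^+-u_1^-$. Also $\|u_1^\pm\mp1\|_{H^1(I)}\lesssim\epsilon(f)$. So for small $\epsilon(f)$,
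$$\text{some finite partial sum of }\sum_rw_r\text{ is at least 1 on }I.\tag{10}$$

The next lemma says that $q$ cannot change much across a family of curves that bend. Write $G_\ell(t,D)$ for the average of $G(\cdot,D)$ over $B(t,\ell)$. The operator $M$ acts in the variable $t$.

**Lemma 4.** Let $0<\ell\le r$ and $\mathcal D=\pm[r/2,2r]$. Let $\pi$ be a finite measure on $B(t_0,h)$, where $B(t_0,h+\ell)\subset I$, and write $\|\cdot\|$ for the norm of $L^2(\pi)$. Suppose that for a.e. $D\in\mathcal D$,
$$\|b_\ell(\cdot,D)\|\ge\beta>0,\qquad\ell\,\|\partial_Db_\ell(\cdot,D)\|\lesssim\beta.$$
Then
$$|w_r^\pm(t_0)|\lesssim\int_{\mathcal D}\Theta(D)\,dD,\qquad\text{where }\ \Theta(D)=\frac{\|G_\ell(\cdot,D)\|}\beta+\frac h\ell\,MG(t_0,D).$$

*Proof.* Write $b=b_\ell$, let a dot denote $\partial_D$, and put $\Phi=\Delta_\ell[f(s(\cdot),s(\cdot+D))]$. Both $b$ and $\Phi$ are Lipschitz in $D$, and $\dot\Phi=\Delta_\ell[q(\cdot,D)s'(\cdot+D)]$.

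The operator $\Delta_\ell$ annihilates $1$ and $s$. Along the curve, $\nabla f$ varies by at most $2\ell G_\ell(t,D)$ over $B(t,\ell)$. Hence
$$\Phi=qb+O(\ell G_\ell),\qquad\dot\Phi=q\dot b+O(G_\ell).$$

Put $q_*(D)=q(t_0,D)$. On the support of $\pi$ we have $|q-q_*|\le2h\,MG(t_0,D)$. So $e_0=\Phi-q_*b$ and $e_1=\dot\Phi-q_*\dot b$ satisfy
$$\|e_0\|\lesssim\ell\Theta\|b\|,\qquad\|e_1\|\lesssim\Theta\|b\|.$$

Consider the Lipschitz function $Q(D)=\langle\Phi,b\rangle/\|b\|^2$. We have
$$Q-q_*=\frac{\langle e_0,b\rangle}{\|b\|^2},\qquad\dot Q=\frac{\langle e_1,b\rangle+\langle e_0,\dot b\rangle-2(Q-q_*)\langle b,\dot b\rangle}{\|b\|^2}.$$
Thus $|Q-q_*|\lesssim\ell\Theta$ and $|\dot Q|\lesssim\Theta$. For a.e. $D_1,D_2\in\mathcal D$, it follows that
$$|q_*(D_1)-q_*(D_2)|\lesssim\ell\Theta(D_1)+\ell\Theta(D_2)+\int_{\mathcal D}\Theta.$$
Average over $|D_1|\in[r,2r]$ and $|D_2|\in[r/2,r]$, and use $\ell\le r$. ∎

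**Proof of Theorem D(b).** Assume PU. Let $|x|\le R$, $t_0=s^{-1}(x)$ and $a=a_r(x)$.

Suppose first that $a^2\le\kappa/2$. We apply Lemma 4 with $\ell=r$, $h=a/\lambda$ and $\pi(dt)=\theta_{r,x}(s(t))\,dt$. Since $\int\theta_{r,x}=a^2$, condition (2) gives $\|b_r\|\gtrsim r$. Also
$$r|\partial_Db_r|\lesssim|s'(t+D+r)-s'(t+D)|+|s'(t+D)-s'(t+D-r)|,$$
so (3) and Lemma 1(iv) give $r\|\partial_Db_r\|\lesssim r$. The lemma therefore applies with $\beta\asymp r$. After Cauchy–Schwarz it yields
$$\frac{r\,w_r(t_0)^2}{a^2}\lesssim\int_{r/2\le|D|\le2r}\Big[\frac1{a^2}\int\theta_{r,x}(s(t))\,MG(t,D)^2\,dt+MG(t_0,D)^2\Big]dD.$$
If instead $a^2>\kappa/2$, the left side is $O(r\,w_r(t_0)^2)$.

Integrate in $x$ and sum over $r$. By Lemma 1(ii), the maximal theorem and (9), the functions $\tilde w_r=w_r\circ s^{-1}$ satisfy
$$\sum_rr\int_{-R}^R\big(\tilde w_r'^2+\tilde w_r^2/a_r^2\big)dx\lesssim\epsilon(f)^2.$$
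Multiply them by a fixed cutoff, and use (10) and Lemma 1(iii). This gives $\operatorname{Cap}_\sigma([-R+1,R-1])\lesssim\epsilon(f)^2$, which is arbitrarily small. ∎

We also need a version adapted to thin sets.

**Lemma 5.** Let $K$ be compact with positive logarithmic capacity, and let $A\ge1$. Suppose that for all small $r$, each sign $\pm$, and a.e. $t_0$ within distance $r$ of $K$, there are $\ell\le r$ and $t_1\in B(t_0,A\ell)$ with
$$|b_\ell(t_1,D)|\ge1/A\qquad\text{for all }D\in\pm[r/2,2r].$$
Then PU fails.

*Proof.* Assume PU, and put $E_r(t)=\int_{r/2\le|D|\le2r}MG(t,D)^2\,dD$. Then $\sum_r\int E_r\lesssim\epsilon(f)^2$.

The bound $\ell|\partial_Db_\ell|\lesssim1$ always holds, and $G_\ell(t_1,D)\lesssim MG(t_0,D)$. Apply Lemma 4 with $\pi$ the unit mass at $t_1$. Together with (9), it gives
$$r^{-1}w_r^2+r\,w_r'^2\lesssim E_r$$
a.e. within distance $r$ of $K$. Hence $w_r(t)^2\lesssim\int_{B(t,r)}E_r$ for all $t\in K$ and all small $r$.

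Let $\mu$ be a probability measure on $K$ of finite logarithmic energy. With $J$ ranging over dyadic intervals of length $r$,
$$\int|w_r|\,d\mu\lesssim\Big(\sum_J\mu(J)^2\Big)^{1/2}\Big(\int E_r\Big)^{1/2}.$$
Finite energy gives $\sum_r\sum_J\mu(J)^2<\infty$. The finitely many remaining scales contribute $O(\epsilon(f))$, by (9). So $\sum_r\int|w_r|\,d\mu\lesssim\epsilon(f)$, which contradicts (10). ∎

## 5. Coefficients without pathwise uniqueness

### Proof of Theorem B(b)

We may shrink $K$ to a compact Lebesgue-null set of positive logarithmic capacity. Indeed, a set of positive Lebesgue measure contains a compact set with $0<\mathcal H^{1/2}<\infty$, and such a set has positive logarithmic capacity by Frostman's lemma [9, Ch. 8].

Decompose $\mathbb R\setminus K$ into non-overlapping intervals $J_i=[z_i,z_i+|J_i|]$, locally finite in $\mathbb R\setminus K$, with $|J_i|\le\operatorname{dist}(J_i,K)/10$. For a small constant $\varepsilon$, choose $\ell_i>0$ with $|J_i|\in2\ell_i\mathbb N$ and $\ell_{i+1}\le\varepsilon\ell_i$.

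Let $\phi$ be smooth, 2-periodic and zero near 0, with $0\le\phi\le\phi(1)=1/4$ and $|\phi'|\le1/2$. Put
$$s(t)=t+\sum_i1_{J_i}(t)\,\ell_i\,\phi\big((t-z_i)/\ell_i\big).$$
This map fixes $K$ pointwise, is smooth off $K$, and has slopes in $[1/2,3/2]$. Set $\sigma=s'\circ s^{-1}$ off $K$ and $\sigma=1$ on $K$.

We check the hypothesis of Lemma 5. Almost every $t_0$ within distance $r$ of $K$ lies in some $J_i$, and then $|J_i|\le r/10$. Take $\ell=\ell_i$, and let $t_1\in J_i$ be a nearest point of the form $z_i+(2n+1)\ell$. The right and left increments of $s$ at $t_1$, with step $\ell$, are $3\ell/4$ and $5\ell/4$.

For $|D|\ge r/2$, the interval $B(t_1+D,\ell)$ misses $J_i$. The terms of $s$ with index greater than $i$ sum to at most $\varepsilon\ell$. Those with smaller index have second derivative $O(\varepsilon/\ell)$. So the two increments at $t_1+D$ differ by $O(\varepsilon\ell)$, and each is at least $\ell/2$. Hence, for small $\varepsilon$,
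$$b_\ell(t_1,D)\ge\tfrac12\big(\tfrac43-\tfrac45\big)-O(\varepsilon)\ge\tfrac15 .$$
Lemma 5 applies. ∎

### Proof of Theorem C

Write $r=2^{-k}$. Summing two geometric series gives
$$|\sigma(x+rv)-\sigma(x)|\lesssim c_k(1+|v|).\tag{11}$$
If $\sum2^{-k}c_k^{-2}=\infty$, PU follows from the part of Theorem A already proved.

For the converse, we claim that there is $A$ such that for all large $k$, all $t_0$, and $r/2\le|D|\le2r$,
$$\int_{B(t_0,Ar)}b_r(t,D)^2\,dt\gtrsim r\,c_k^2.\tag{12}$$

Put $x_0=s(t_0)$, $\sigma_0=\sigma(x_0)$ and $S(\tau)=\int_0^\tau(\sigma(x_0+\sigma_0v)-\sigma_0)\,dv$. For $|\tau|\le(A+3)r$,
$$s(t_0+\tau)-x_0-\sigma_0\tau=\int_{x_0}^{s(t_0+\tau)}\Big(1-\frac{\sigma_0}{\sigma(u)}\Big)du=S(\tau)+O_A(rc_k^2).$$
For the last equality, note that the integrand is $O_A(c_k)$ by (11). So the upper limit is $x_0+\sigma_0\tau+O_A(rc_k)$, and the integrand is $(\sigma-\sigma_0)/\sigma_0+O_A(c_k^2)$.

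Write $S_2(\tau)=S(\tau+r)-2S(\tau)+S(\tau-r)$. Expanding the ratios in $b_r$ gives, for $|\tau|\le Ar$,
$$b_r(t_0+\tau,D)=F(\tau)+O_A(c_k^2),\qquad F(\tau)=\frac{S_2(\tau+D)-S_2(\tau)}{\sigma_0r}.$$

By (11), $|F|\lesssim c_k$ on all of $\mathbb R$. Moreover, $F$ is an absolutely convergent trigonometric series with frequencies $\omega_j=2^j\sigma_0$ and amplitudes
$$\frac{8c_j\sin^2(\omega_jr/2)\,|\sin(\omega_jD/2)|}{\sigma_0\,\omega_jr}.$$
Choose $j$ with $\omega_jr\in(1/2,1]$. Its amplitude is comparable to $c_k$.

Let $\varphi$ be a Schwartz function with $\hat\varphi(1)=1$ and $\operatorname{supp}\hat\varphi\subset(1/2,2)$. Then
$$\Big|\int F(\tau)\,\omega_j\varphi(\omega_j\tau)\,d\tau\Big|\gtrsim c_k.$$
For a large fixed $A$, the region $|\tau|>Ar$ contributes less than half of this. Cauchy–Schwarz gives $\int_{-Ar}^{Ar}F^2\gtrsim rc_k^2$. Since $c_k\to0$, (12) follows.

By (11), $V_r+r^2\lesssim c_k^2$, so $a_r\gtrsim r/c_k$, which is much larger than $r$. Summing (12) over disjoint intervals in the middle half of the tent gives
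$$\int\theta_{r,x}\,b_r^2\gtrsim a_r(x)^2c_k^2\gtrsim r^2.$$
Condition (2) is automatic for any finite set of scales, so $\sigma$ is non-resonant.

By (3), $b_r(t,D)^2\lesssim V_r(s(t))$. So (12) and (3) give $\inf V_r\gtrsim c_k^2$ for large $k$. For the other $k$, $\inf V_r>0$ by periodicity.

Finally, $\sum w_r\ge1$ on $[0,1]$ forces $\sum\|w_r\|_{L^2(0,1)}\ge1$. By Cauchy–Schwarz, every elliptic coefficient therefore satisfies
$$\operatorname{Cap}_\sigma([0,1])\ge\Big(\sum_r\frac r{\inf_{[0,1]}V_r}\Big)^{-1}.\tag{13}$$
If $\sum2^{-k}c_k^{-2}<\infty$, this is positive, and Theorem D(b) shows that PU fails. ∎

### Proof of Theorem A, 1 ⇒ 2

Suppose the integral converges.

**The case $p\ge2$.** The numbers $d_k=2^{-k}\rho(2^{-k})^{-2}$ are summable. So are $\tilde d_k=\sum_j2^{-|j-k|/2}d_j\ge d_k$. Put $c_k=(2^k\tilde d_k)^{-1/2}$. Then
$$c_k\le\rho(2^{-k}),\qquad2^{-3/4}\le c_{k+1}/c_k\le2^{-1/4},\qquad\sum2^{-k}c_k^{-2}<\infty.$$
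By (11), the corresponding Weierstrass coefficient has uniform modulus of continuity $O(\rho)$. By Theorem C it does not satisfy PU.

**The case $p<2$.** The sequence $N_k=2^k\rho(2^{-k})^p$ is nondecreasing, and $\sum1/N_k<\infty$. For $n\ge1$, put
$$k_n=40n+\#\{k:N_k<3^n\},\qquad r_n=2^{-k_n}.$$
Then $r_{n+1}\le2^{-40}r_n$ and $N_{k_n}\ge3^n$. Exchanging the order of summation shows that $\sum_n3^{-n}k_n<\infty$.

Let $S_n=\{\sum_{i\le n}e_ir_i:e_i\in\{-1,0,1\}\}$, and let $K$ be the set of the corresponding infinite sums. Two points of $K$ whose digits first differ at place $n$ are at least $r_n/2$ apart. So the uniform product measure on $K$ has logarithmic energy $\lesssim\sum3^{-n}k_n<\infty$.

Let $v_0=1+1_{(0,\infty)}$. Obtain $v_n$ from $v_{n-1}$ by exchanging the values 1 and 2 on $S_{n-1}+(-r_n,r_n)$. Then $v_n$ jumps exactly at the $3^n$ points of $S_n$. Off the null set $K$, the $v_n$ converge to a locally constant function $v$, which equals $v_n$ outside the $2r_{n+1}$-neighbourhood of $S_n$. Set $v=1$ on $K$, and put
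$$s(t)=\int_0^tv,\qquad\sigma=v\circ s^{-1}.$$

For $r_{n+1}\le h<r_n$, comparison with $v_n\circ s^{-1}$ gives
$$\omega_{p,R}(h)^p\lesssim3^nh+3^nr_{n+1}\lesssim N_{k_n}h\le\rho(h)^p,$$
where the last step uses concavity.

It remains to check the hypothesis of Lemma 5. Take $D>0$; the other sign is symmetric. Let $r$ be small, let $\operatorname{dist}(t_0,K)\le r$, and let $m$ be minimal with $r_m\le20r$. Then $t_0$ is within $r$ of a cluster $K\cap B(z,2r_m)$ with $z\in S_{m-1}$. Let $t_1$ be the rightmost point of that cluster. Then $|t_1-t_0|\le81r$, and $K$ misses $(t_1,t_1+10r)$.

One of the two values $\ell=r/4$ and $\ell=2^{-20}r/4$ satisfies $2^{10}r_{n+1}\le\ell\le2^{-10}r_n$ for some $n$. For this $\ell$, the two increments of $s$ at $t_1$ are $\ell$ and $2\ell$ in some order, up to an error of $\ell/256$. For $D\in[r/2,2r]$, $s$ is affine on $B(t_1+D,\ell)$ with slope at least 1. Hence $|b_\ell(t_1,D)|\ge1/3$, and Lemma 5 shows that PU fails. ∎

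## 6. Non-resonance cannot be omitted

The following example is modelled on Shepp's recurrent random walks with large steps [14].

**Proposition 6.** There is a continuous elliptic $\sigma$ that satisfies PU and has $\operatorname{Cap}_\sigma([0,1])>0$.

*Proof.* Let $\sigma=1+\sum_{k\ge1}c_k\cos(n_kx)$, with $c_1=1/4$, $n_1=1$ and $0<c_{k+1}\le c_k/100$. Put $A_k=1+\sum_{j\le k}c_jn_j$. For $z>0$,
$$|\sigma(x+z)-\sigma(x)|\le\rho(z):=z+2\sum_jc_j\Big|\sin\frac{n_jz}2\Big|\le A_kz+2c_{k+1}\Big|\sin\frac{n_{k+1}z}2\Big|+3c_{k+2}.$$

Suppose $n_k$ and $c_{k+1}$ have been chosen. The integral
$$\int_0^{1/k}\!\int_0^\pi(A_kz+2c_{k+1}\sin\phi)^{-2}\,d\phi\,dz$$
diverges. So we can choose first $c_{k+2}$ small and then $n_{k+1}$ large, in such a way that
$$\int_0^{1/k}\rho^{-2}\ge1,\qquad n_{k+1}\ge\max\big(100\pi A_k/c_{k+1},\ 2^kc_{k+2}^{-2}\big).$$
Then $\int_{0+}\rho^{-2}=\infty$. The local-time form of the Yamada–Watanabe theorem does not require $\rho$ to be monotone [13, §IX.3], so PU holds.

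On the other hand, $\sigma(u+\pi/n_{k+1})-\sigma(u)$ differs from $-2c_{k+1}\cos(n_{k+1}u)$ by at most $c_{k+1}/25$. By (3), $V_r\gtrsim c_{k+1}^2$ whenever $r\ge1/n_{k+1}$. The sum in (13) is therefore $\lesssim\sum_k(n_kc_{k+1}^2)^{-1}<\infty$. ∎
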